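\documentclass[12pt, leqno]{article}
\usepackage{amsmath, amssymb, fullpage}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ra}{\rightarrow}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Disc{\operatorname{Disc}}
\newcommand\Res{\operatorname{Res}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\adj{\operatorname{adj}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{question}[proposition]{Question}
\newtheorem{lemma}[proposition]{Lemma}
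\newenvironment{notation}{\vspace{2 ex}{\noindent{\bf Notation. }}}{\vspace{2 ex}}

\title{Counting global Galois representations to the wreath product $S_2\wr S_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kedlaya and Wood proved mass formulas for local Galois representations to wreath products, and Wood asked whether such formulas predict the number of global representations. We prove that they do for $S_2\wr S_4$, the Weyl group of type $B_4$. We count its representations over $\Q$ by conductor, with any finite set of local conditions, and the leading constant is the product of the local masses. The obstacle is the $2$-torsion in the class groups of quartic fields. We show that its average size over $S_4$-quartic fields of discriminant at most $X$ is $O((\log X)^\eps)$, where previous bounds were powers of $X$.
\end{abstract}

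\section{Introduction}

Kedlaya \cite[Theorem 8.5]{Kedlaya} found a mass formula for the groups $S_2\wr S_n$ that holds at every prime, wild or tame. For $\Gamma=S_2\wr S_4$, a group of order $384$, it reads
\begin{equation}\label{E:mass}
\frac{1}{|\Gamma|}\sum_{\rho: G_{\Q_p}\ra\Gamma}\frac{1}{p^{c(\rho)}}=1+\frac2p+\frac5{p^2}+\frac7{p^3}+\frac5{p^4},
\end{equation}
where $c(\rho)$ is the Artin conductor exponent of $\rho$ in the reflection representation. Wood \cite{Wood} obtained mass formulas for all iterated wreath products of symmetric groups, and interpreted them by towers. A representation to $\Gamma$ is a tower $M/L$ with $L$ quartic and $M$ quadratic over $L$, and $c$ is the valuation of
\begin{equation}\label{E:cond}
\Disc(L)\,N(\Disc(M|L)).
\end{equation}
For a global representation we call the absolute value of \eqref{E:cond} its \emph{conductor}.

Bhargava \cite[Section 8.2]{BhMass} asked whether the product of local masses governs the number of global fields, and Wood \cite[Question 5.1]{Wood} raised this question for counting functions that have a mass formula. To state it with local conditions, let $S$ be a finite set of places of $\Q$ containing $2$ and $\infty$. For each place $v$, let $\Sigma_v$ be a conjugation-invariant set of maps $G_{\Q_v}\ra\Gamma$, consisting of all maps if $v\notin S$. Put
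$$
m_p=\frac1{|\Gamma|}\sum_{\rho\in\Sigma_p}p^{-c(\rho)},\qquad m_\infty=\frac{|\Sigma_\infty|}{|\Gamma|},\qquad
C_\Sigma=\frac{m_\infty}{2}\prod_p\Big(1-\frac1p\Big)^2m_p .
$$
Let $N_\Sigma(X)$ be the number of conjugacy classes of surjections $G_\Q\ra\Gamma$ of conductor at most $X$ whose restriction at each $v$ lies in $\Sigma_v$. Our main theorem answers the question affirmatively.

\begin{theorem}\label{T:main}
For every $\eps>0$, we have
$$N_\Sigma(X)=C_\Sigma X\log X+O_{\Sigma,\eps}\big(X(\log X)^\eps\big).$$
With no local conditions, the constant is
$$
\frac{19}{192}\prod_p\Big(1-\frac1p\Big)^2\Big(1+\frac2p+\frac5{p^2}+\frac7{p^3}+\frac5{p^4}\Big).
$$
\end{theorem}

In particular the local behaviors at different places are independent, with the probabilities given by the masses.

The group $S_2\wr S_2$, which Wood singled out, was settled by Altu\u{g}, Shankar, Varma, and Wilson \cite{ASVW}, using its outer automorphism. Ordered by $\Disc(M)$, towers with group $S_2\wr S_4$ were counted by Kl\"uners \cite{Kluners}. In that ordering, as in the inductive method of \cite{ALOWW}, the sum over $L$ converges. In ours it diverges, and every range of $\Disc(L)$ up to $X$ contributes. Yuan \cite{Yuan} recently evaluated a divergent sum of this kind over cubic base fields, where Bhargava \cite{BhQuartic} has computed the average $2$-torsion of the class group. For the general conjecture on leading constants, see \cite{LS}.

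Write $h_2(L)$ for the size of the $2$-torsion in the class group of $L$. An unramified $M/L$ has conductor $|\Disc L|$, so to count towers we need the average of $h_2(L)$ to be smaller than $\log X$. For quartic $L$, the best bound we know in the literature comes from the pointwise estimate $h_2(L)\ll|\Disc L|^{0.2785}$ of \cite{BSTTTZ}.

\begin{theorem}\label{T:torsion}
The sum of $h_2(L)$ over $S_4$-quartic fields with $|\Disc L|\leq X$ is $O_\eps(X(\log X)^\eps)$.
\end{theorem}

In Section~\ref{S:proof}, we deduce Theorem~\ref{T:main} from a refined form of Theorem~\ref{T:torsion}. Like \cite{Yuan}, this step uses a zero density estimate. In Section~\ref{S:quartic}, we reduce the torsion bound to a count of pairs of square classes in the cubic resolvent. In Section~\ref{S:forms}, we attach two binary quadratic forms to such a pair, and show that they nearly determine the cubic field. In Section~\ref{S:average}, we sum over the quadratic forms. Section~\ref{S:further} says what remains open.

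\begin{notation}
Throughout, $L$ is an $S_4$-quartic field and $K$ is a cubic field, each up to isomorphism, and $D_F=|\Disc F|$. We write $F(S,2)$ for the group of classes in $F^\times/F^{\times2}$ with even valuation at all primes not above $S$. Its order is at most $2^rh_2(F)$, where $r$ is the number of places above $S$. Let $n_L$ be the product of the odd primes all of whose ramification indices in $L$ are even. The functions $\tau$ and $\omega$ count divisors and prime divisors, and $s(n)$ is the largest integer whose square divides $n$. Implied constants may depend on $S$ and $\eps$, and $C$ denotes a constant that may change from line to line.
\end{notation}

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

The proof rests on the following estimate, which is established in Sections~\ref{S:quartic}--\ref{S:average}. Summing it over $n$ gives Theorem~\ref{T:torsion}.

\begin{theorem}\label{T:key}
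For $Y\geq2$ and $n\geq 1$, we have
$$
\sum_{D_L\leq Y,\ n_L=n}h_2(L)\ll 128^{\omega(n)}n^{-2}\,Y(\log Y)^\eps .
$$
\end{theorem}

We also use the count of quartic fields with local conditions. Prescribe the algebra $L_v$ for $v\in S$, and its splitting type at the primes of a squarefree $m$ prime to $S$. For some absolute $\delta>0$, the number of such $L$ with $D_L\leq Y$ is
\begin{equation}\label{E:quartic}
\frac{Y}{2|\Aut L_\infty|}\prod_p\Big(1-\frac1p\Big)\sum_{L_p\text{ allowed}}\frac{|\Disc L_p|_p}{|\Aut L_p|}+O(m^CY^{1-\delta}).
\end{equation}
The main term is Bhargava's \cite{BhQuartic,BhMass}. The error term comes from the congruence count and tail estimate of \cite[Sections 4--5]{BBP}; see also \cite{EPW} and \cite[Lemmas 4.1--4.3]{Yuan}.

Since $\Aut L$ is trivial, the conjugacy classes of maps $G_\Q\ra\Gamma$ that surject onto $S_4$ correspond to pairs $(L,\psi)$, with $\psi$ a character of $G_L$ of order at most $2$. For fixed $L$, let $\Phi_L(s)$ be the sum of $N(\operatorname{cond}\psi)^{-s}$ over the $\psi$ allowed by $\Sigma$. Poisson summation on the ideles modulo squares (see \cite{FLN}) gives
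$$
\Phi_L(s)=\sum_{a\in L(S,2)}\Phi_{L,a}(s),\qquad
\Phi_{L,a}(s)=E_a(s)\prod_{\fp\nmid S}\Big(1+\frac{\chi_a(\fp)}{N\fp^{s}}\Big).
$$
Here $\chi_a$ is the character of $L(\sqrt a)/L$, and
$$E_a(s)=2^{-r}\sum_{\psi_S}\psi_S(a)N(\operatorname{cond}\psi_S)^{-s},$$
where $\psi_S$ runs over the allowed tuples of local characters at the $r$ places of $L$ above $S$. There are $O(h_2(L))$ terms $\Phi_{L,a}$. Each is $L(s,\chi_a)$ times a function that is holomorphic and uniformly bounded for $\Re s\geq3/4$, and its coefficients are bounded by a constant times those of $\zeta(s)^4$. Only $\Phi_{L,1}$ can have a pole there. We call its residue $r_L$, and note that $0\leq r_L\ll(\log D_L)^3$.

\begin{lemma}\label{L:irred}
Either $\operatorname{Ind}_L^\Q\chi_a$ is irreducible, or $a$ is represented by a squarefree integer $d$ and $\operatorname{Ind}\chi_a=\chi_d\oplus(\rho_L\otimes\chi_d)$, where $\rho_L$ is the standard three-dimensional representation. In the second case, the primes of $d$ outside $S$ divide $n_L$.
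\end{lemma}
\begin{proof}
The representation is by signed permutation matrices, and all permutations occur. If it is reducible, it commutes with a nonzero real matrix $(\epsilon_{ij})$ with zero diagonal. By double transitivity we may take the other entries to be $\pm1$. For distinct indices, the products $\epsilon_{ij}\epsilon_{ji}$ and $\epsilon_{ij}\epsilon_{jk}\epsilon_{ki}$ do not depend on the indices. Reversing a triangle shows that the first is $1$, and after a change of sign so is the second. Then $1+(\epsilon_{ij})$ has rank one. Its image affords a character $\chi_d$, which restricts to $\chi_a$ by Frobenius reciprocity. The last assertion holds because $d\in L(S,2)$.
\end{proof}

Let $\pi=\pi_{L,a}$ be the constituent of dimension $3$ or $4$. It is cuspidal automorphic: in dimension $3$ because it is irreducible and monomial \cite{JPSS}, and in dimension $4$ because it is irreducible, solvable, and orthogonal \cite[Theorem A]{Ram}. Its conductor is $O(D_L)$, and each $\pi$ comes from $O(1)$ pairs $(L,a)$.

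Kowalski and Michel \cite[Theorem 2]{KM} consider a family of $Y^{O(1)}$ cuspidal representations of $\GL_n$ of conductor $Y^{O(1)}$ that have the same infinite component and satisfy the Ramanujan bound. They show that the $L$-functions have in total $O(T^CY^{C(1-\alpha)})$ zeros with $\Re s\geq\alpha\geq3/4$ and $|\Im s|\leq T$. Take $\alpha$ close to $1$ and $T$ a small power of $Y$. Then all but $O(Y^{1/2})$ of the pairs $(L,a)$ with $Y<D_L\leq2Y$ have no such zero, and we call those pairs \emph{good}.

For a good pair, the Borel--Carath\'eodory theorem gives $\log L(s,\pi)\ll\log Y$ in a smaller rectangle. Perron's formula then gives, as in \cite[Lemma 2.1]{GS},
\begin{equation}\label{E:short}
L(s,\pi)=\Big(1+O\Big(\frac1{\log Y}\Big)\Big)\prod_{p\leq y}L_p(s,\pi),\qquad y=(\log Y)^C,
\end{equation}
for large $Y$, $\Re s\geq1-1/\log\log Y$, and $|\Im s|\leq T/2$.

\begin{lemma}\label{L:residue}
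We have $\sum_{D_L\leq X}r_L/D_L=C_\Sigma\log X+O(\log\log X)$.
\end{lemma}
\begin{proof}
Let $Y<D_L\leq Y'\leq 2Y$, and define $u_p(L)=O(1/p)$ by
$$1+u_p(L)=(1-1/p)\prod_{\fp|p}(1+1/N\fp).$$
If $(L,1)$ is good, then up to a factor $1+O(1/\log Y)$, the residue $r_L$ is
$$E_1(1)\prod_{p\in S}(1-1/p)\prod_{p\leq y,\ p\notin S}(1+u_p(L)).$$
The other fields are negligible for both expressions. Expand the last product as a sum over $y$-smooth $m$. By Rankin's method, the terms with $m$ larger than a small power of $Y$ total $O(1/\log Y)$. We sum the others over $L$ by \eqref{E:quartic}.

By \cite[Lemma 2.2]{Wood}, the mass $m_p$ is the sum over $L_p$ of $|\Disc L_p|_p/|\Aut L_p|$ times the mass of the allowed characters of $L_p$. For $p\notin S$ the latter is $\prod_{\fp|p}(1+1/N\fp)$, and its product over the places in $S$ is $E_1(1)$. Also $u_p$ has mean $O(p^{-2})$ by \eqref{E:mass}. So $\sum r_L=C_\Sigma(Y'-Y)+O(Y/\log Y)$, and partial summation finishes the proof.
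\end{proof}

Now we sum the coefficients of each $\Phi_{L,a}$ up to $N=X/D_L$. Let $\mathcal E(L,a)$ be this sum, less $r_LN$ if $a=1$. Trivially $\mathcal E(L,a)\ll N(\log X)^3$. Put $N_0=\exp((\log X)^\eps)$. There are three ranges.

If $D_L\leq X^{1/100}$, the convexity bound gives $\mathcal E(L,a)\ll D_LN^{9/10}$, for a total of $O(X^{0.95})$.

If $D_L>X/N_0$, the coefficient sum is $O(N(\log N_0)^3)$. By Theorem~\ref{T:torsion} and Lemma~\ref{L:residue}, the errors total $O(X(\log X)^{5\eps})$.

In the range between, the trivial bound disposes of the pairs that are not good. By Theorem~\ref{T:key}, it also shows that the reducible pairs with $|d|>(\log X)^{10}$ contribute $O(X)$. For the remaining pairs, apply Perron's formula at height $(\log X)^{10}$ and move to the line $\Re s=1-1/\log\log X$. On the new contour $\Phi_{L,a}\ll(\log\log X)^C$, by \eqref{E:short} and the elementary bound for $L(s,\chi_d)$. Since $N\geq N_0$, we get $\mathcal E(L,a)\ll N(\log X)^{-3}$, and these errors total $O(X)$.

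So the number of allowed $(L,\psi)$ of conductor at most $X$ is $C_\Sigma X\log X+O(X(\log X)^{5\eps})$. It remains to discard those whose image is not $\Gamma$.

Every proper $S_4$-submodule of $\F_2^4$ lies in the sum zero submodule. So if $M=L(\sqrt\alpha)$ has smaller image, then $N\alpha$ is $1$ or $\Disc L$ modulo squares. This confines $N(\Disc(M|L))$ to two square classes, and hence to $O(N^{1/2})$ values. Each value occurs $O(h_2(L)N^\eps)$ times. By Theorem~\ref{T:torsion}, the number discarded is
$$\ll\sum_{D_L\leq X}h_2(L)(X/D_L)^{2/3}\ll X(\log X)^\eps .$$
Finally, $\Gamma$ has $76$ elements of order at most $2$, so without local conditions $m_\infty=19/96$. With \eqref{E:mass}, this proves Theorem~\ref{T:main}.

\section{Class groups of quartic fields}\label{S:quartic}

We deduce Theorem~\ref{T:key} from the following bound. For monogenized cubic fields ordered by height, the corresponding moment was bounded in \cite{BSS} by a different method.

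\begin{proposition}\label{P:cubic}
We have $\sum_{D_K\leq X}h_2(K)^2\ll X(\log X)^\eps$.
\end{proposition}

Let $K$ be the cubic resolvent of $L$, and let $n=n_L$. Then $D_L$ is the absolute discriminant of an order in $K$ \cite{BhQuartic}. At $p\mid n$ the inertia group is tame, generated by a double transposition or a $4$-cycle, and so $v_p(D_L)=v_p(D_K)+2$. Thus $n^2D_K\leq D_L$. At an odd $p\nmid n$, the inertia group $I_p$ has an orbit of odd length on the four embeddings of $L$, and hence has a fixed point.

Let $P=\F_2^4$ be the permutation module of $L$, let $P_0$ be its sum zero submodule, and let $V=P_0/\F_2$. Then $V$ is a direct summand of the permutation module of $K$, so $H^1(\Q,V)\subset K^\times/K^{\times2}$. Let $\mathcal H$ be the group of classes trivial on $I_p$ for all $p\nmid2n$. These have even valuation away from $2n$, so $|\mathcal H|\ll8^{\omega(n)}h_2(K)$.

The embeddings of $L$ form a $V$-torsor. Its class lies in $\mathcal H$ and determines $L$. So at most $|\mathcal H|$ fields $L$ have the given $K$ and $n$.

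There are at least $h_2(L)/2$ classes $\alpha\in L^\times/L^{\times2}=H^1(\Q,P)$ with square norm and all valuations even. Lift each to $H^1(\Q,P_0)$. For $p\nmid2n$, the fixed point makes the sum map $P^{I_p}\ra\F_2$ onto, so $H^1(I_p,P_0)$ injects into $H^1(I_p,P)$. Hence the lift is trivial on $I_p$, and it maps into $\mathcal H$. Two classes with the same image differ by a rational number with even valuations in $L$, which we may take to divide $2n$. Therefore $h_2(L)\ll2^{\omega(n)}|\mathcal H|$.

The sum in Theorem~\ref{T:key} is thus $\ll128^{\omega(n)}\sum_{D_K\leq Y/n^2}h_2(K)^2$, and it remains to prove Proposition~\ref{P:cubic}.

\section{Cubic fields and pairs of quadratic forms}\label{S:forms}

We may restrict to $X<D_K\leq2X$. Put $U=X^{1/12}$.

Let $\cL$ be the space of lattices of covolume $1$ in $\R^2$, with its invariant probability measure. For a homogeneous polynomial $F$ on $\R^2$, let $\|F\|$ be its maximum modulus on the unit circle. We call $F$ \emph{integral} on $\Lambda\in\cL$ if it has integer coefficients in a basis of $\Lambda$. Let $1/t$ be the length of a shortest vector of $\Lambda$. The set where $t\geq T$ has measure $O(T^{-2})$. In a reduced basis, with coordinates $(u,v)$, a form of degree $m$ satisfies
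\begin{equation}\label{E:coeff}
\text{coefficient of }u^{m-i}v^i\ \ll\ \|F\|\,t^{2i-m}.
\end{equation}

Let $\cF(\Lambda)$ be the set of integral cubic forms $f$ with $\|f\|\leq CU^3$ whose associated ring is the maximal order of a field $K=K_f$ in our range. The group $\SL_2(\R)$ is transitive on real cubic forms of given nonzero discriminant. So by unfolding, each $K$ has weight $\gg1$ in $\int_{\cL}\sum_{f\in\cF(\Lambda)}$.

Let $S(K)$ be the group of square classes $\delta$ with $N\delta>0$ and $(\delta)$ the square of an ideal. It has order at least $h_2(K)$. There are $O(X)$ fields $K$, so it suffices to bound the integral over $\cL$ of the number of tuples $(f,\delta,\delta',\delta'')$, where $f\in\cF(\Lambda)$ and the three classes in $S(K_f)$ are nontrivial with product $1$.

Fix $\Lambda$ and $f=f_0u^3+f_1u^2v+\cdots$, and let $\theta\in K$ be a root of $f(u,1)$. Given a representative $\delta$ and $x\in K$, let $Q_x$ be the rational quadratic form with
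$$Q_x(\theta,1)=\delta x^2 .$$
The pencil in the next lemma is Bhargava's \cite{HCL}, and the idea of representing a $2$-torsion class by a short vector is used in \cite{BSTTTZ}.

\begin{lemma}\label{L:lattice}
The $x$ for which $Q_x$ is integral form a lattice $V_\delta$, with the following properties.
\begin{enumerate}
\item[(a)] There is a Euclidean norm $|x|\asymp\|Q_x\|^{1/2}$ in which $V_\delta$ has covolume $\asymp U^3$.
\item[(b)] For an integer $m\geq1$, the $x$ with $mQ_x$ integral lie in a lattice containing $V_\delta$ with index at most $m^{3/2}$.
\item[(c)] For nonzero $r\in\Q^2$, the ternary form $x\mapsto Q_x(r)$ is nondegenerate.
\item[(d)] If $x\in V_\delta$ is primitive, then $Q_x$ has squarefree content. Also, there are a symmetric $2\times2$ matrix $A$ and a vector $w$, with entries integral linear forms, such that $Q_x=-\det A$ and $f\equiv w^t\adj(A)w\pmod{Q_x}$.
\end{enumerate}
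\end{lemma}
\begin{proof}
Write $f'=\partial_uf(\theta,1)$ and $(\delta)=\fb^2$. We have $\cO_K=\langle1,f_0\theta,f_0\theta^2+f_1\theta\rangle$. By Euler's formulas, its dual under $\Tr(yz/f')$ is $I=\langle1,\theta,f_0\theta^2\rangle=\cO_K+\theta\cO_K$, which has norm $1/|f_0|$. So
$$\widetilde A(y,z)=\Tr\Big(\frac{(u-\theta v)yz}{\delta f'}\Big)$$
is an integral pencil of symmetric forms on $\fb$. Since $\Disc f=-f_0N(f')$, its determinant is $-f$. Its adjugate is the form $-f\Tr(\delta f'y^2/(u-\theta v))$ on the trace dual of $\fb$. Evaluating at $(\theta,1)$, we see that this is $-Q_x$ with $x=f'y\in I\fb^{-1}$. Conversely, if $mQ_x$ is integral then $m\delta x^2\in I^2$. This shows that $V_\delta=I\fb^{-1}$, and proves (b), (c), and the claim about the content.

For the rest of (d), choose a basis of $\fb$ in which $y$ is the third coordinate. Let $A$ be the upper left block of $\widetilde A$, let $w$ be the top of its last column, and expand $\det\widetilde A$.

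For (a), we have $|\Disc f|\asymp\|f\|^4$, so the three complex roots of $f$ are at mutual distance $\gg1$. Hence $\|Q_x\|\asymp\sum_i|\delta_i||x_i|^2/n_i^2$, summed over the embeddings of $K$, where $n_i$ is the length of the vector with coordinates $(\theta_i,1)$. We take this sum as $|x|^2$. As $|f_0|\prod n_i\asymp U^3$, the covolume is $\asymp D_K^{1/2}/(|f_0|\prod n_i)\asymp U^3$.
\end{proof}

Given a tuple, let $\lambda_i,\lambda_i',\lambda_i''$ be the successive minima of its three lattices. Permute the classes so that $\lambda_1\leq\lambda_1',\lambda_1''$ and $\lambda_2'\leq\lambda_2''$. Let $x$ be a shortest vector of $V_\delta$. Let $x'=x_2'+jx_1'$ with $0\leq j\leq4$, where $x_1',x_2'$ begin a reduced basis of $V_{\delta'}$.

No nontrivial class of $S(K)$ contains a rational number, since its norm is a square. So $Q_x$ and $Q_{x'}$ have nonzero discriminants and are not proportional. By (c), we can choose $j$ so that $Q_{x'}$ vanishes at no rational root of $Q_x$. Then $\Res(Q_x,Q_{x'})\neq0$.

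Let $H,H'$ be the least powers of $2$ with $\|Q_x\|\leq H^2$ and $\|Q_{x'}\|\leq H'^2$. Then $H\asymp\lambda_1$ and $H'\asymp\lambda_2'$, and Minkowski's second theorem gives
\begin{equation}\label{E:ranges}
1\ll H\ll H',\qquad HH'^2\ll U^3,\qquad HH'\lambda_3''\ll U^3 .
\end{equation}

Part (d) attaches to the tuple two pencils $A,A'$, which we take up to $\GL_2(\Z)$-congruence. Let $\cF(A,A')$ be the set of $f$ occurring in tuples that give this pair. The classes $\delta,\delta'$ are recovered from $f,A,A'$, so we must bound $|\cF(A,A')|$.

Write $-\det A=eQ$ and $-\det A'=e'Q'$, with $Q,Q'$ primitive and $e,e'>0$. Let $\Delta,\Delta'$ be the discriminants of $Q,Q'$, and let $R$ be their resultant. Let $k$ be the largest divisor of the conductor of $\Delta$ with $k^2\mid R$, put $d=|\Delta|^{1/2}/\|Q\|$, and define $k',d'$ likewise. Set
$$
b=\frac{kk'}{dd'}\gg1,\qquad \varrho=\frac{dd'|R|}{\|Q\|^2\|Q'\|^2}.
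$$
Call $p$ \emph{simple} if $p\,\|\,R$ and $p\nmid2ee'\Delta\Delta'$. Then $Q$ and $Q'$ have one common root $r$ modulo $p$, and $A(r),A'(r)$ are forms of rank one over $\F_p$. Put $\xi_p=1$ if they are equivalent and $\xi_p=-1$ if not. For other primes put $\xi_p=0$. The \emph{weight} of $(A,A')$ is
$$
W=(ee')^{3/2}\,b\,\log^4(2+1/\varrho)\prod_p(1+\xi_p)\prod_{p\mid R\text{ not simple}}C(1+v_p(R))^4 .
$$

\begin{proposition}\label{P:fiber}
We have $|\cF(A,A')|\ll W\,U^6/(HH')^3$.
\end{proposition}

For each $f\in\cF(A,A')$ fix $w,w'$ as in (d), and write $\phi,\phi'$ for the bilinear forms $\adj A,\adj A'$. Given two members $f,f^0$, there is a unique rational cubic form $g$ with
$$g\equiv\phi(w,w^0)\pmod Q,\qquad g\equiv\phi'(w',w'^0)\pmod{Q'}.$$
At a root of $Q$ the form $\phi$ has rank one, and similarly for $\phi'$. Hence
\begin{equation}\label{E:third}
g^2-ff^0=QQ'Q''
\end{equation}
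for a rational quadratic form $Q''$. We will see that $Q''$ comes from the third lattice of $f^0$.

\begin{lemma}\label{L:classes}
The set $\cF(A,A')$ can be divided into $O(W/(ee')^{3/2})$ classes so that $g$ is integral and $\|g\|\ll U^3$ whenever $f$ and $f^0$ are in the same class.
\end{lemma}
\begin{proof}
We make one division for each place and take the common refinement.

Fix $p$, and let $\cO$ be the ring of the finite flat subscheme $QQ'=0$ of $\mathbb P^1_{\Z_p}$. A trivialization of the hyperplane bundle turns forms into elements of $\cO$, and identifies $\cO$ with the $p$-integral cubic forms. The ring $\cO$ is the fiber product of the quadratic orders $\cO_1=\cO/(Q)$ and $\cO/(Q')$ over $B=\cO/(Q,Q')$, which has order $p^n$ with $n=v_p(R)$. So $g$ is $p$-integral exactly when $\phi(w,w^0)=\phi'(w',w'^0)$ in $B$. If $n=0$ there is nothing to do.

Let $J$ be the quotient of $\cO_1^2$ by the radical of $\phi$. It is a torsion-free $\cO_1$-module of rank one, and $\phi$ induces a $B$-valued form on $\bar J=J/Q'J$. We bound the number of cyclic submodules of $\bar J$ in two ways.

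As a group, $\bar J$ has order $p^n$ and two generators, so it has $O((n+1)p^{\lfloor n/2\rfloor})$ cyclic subgroups. Next let $\widetilde\cO_1$ be the maximal order and $p^i=[\widetilde\cO_1:\cO_1]$. Then $\widetilde J=\widetilde\cO_1J$ is free, and $p^{n+i}\widetilde J\subset Q'J$. The units of $\widetilde\cO_1$ have $O((n+i+1)^2)$ orbits on $\widetilde J/p^{n+i}\widetilde J$, and $\cO_1^\times$ has index $O(p^i)$ among them. Taking the better bound, $\bar J$ has $O((n+1)^2p^{v_p(k)})$ cyclic submodules. The same holds for $\bar J'$, with $k'$.

Divide the $f$ according to the submodules generated by $w$ and $w'$, and fix a member $f^*$ of each part. For $f$ in that part, $w\equiv\mu w^*$ and $w'\equiv\mu'w'^*$ with $\mu,\mu'\in B^\times$. Then $\mu^2f^*=f=\mu'^2f^*$ in $B$, so $\mu/\mu'$ is a square root of $1$ in $B/\operatorname{Ann}(f^*)$. A quotient of a quadratic $\Z_p$-order has $O(1)$ square roots of $1$, and we subdivide by this value. If $f$ and $f^0$ have the same value, then $\mu\mu^0f^*=\mu'\mu'^0f^*$, as required. We have used $O((n+1)^4p^{v_p(kk')})$ classes.

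Suppose $p$ is simple, so that $B=\F_p$, and $Q,Q'$ generate the maximal ideal of $\mathbb P^1_\Z$ at $r$. The subscheme $f=0$ is $\operatorname{Spec}\cO_K$ \cite{WoodRings}. If it contained $r$, one of $Q,Q'$ would be a uniformizer on it. But both vanish on it to even order above $p$, since $\delta x^2I^{-2}$ is the square of an ideal. So $f(r)\neq0$. Then $w$ and $w'$ generate $\bar J$ and $\bar J'$, and two classes suffice. Moreover $\adj A(r)$ and $\adj A'(r)$ both represent $f(r)$, so $\cF(A,A')$ is empty if $\xi_p=-1$.

At the real place, rotate so that the roots $z_1,z_2$ of $Q$ and $z_3,z_4$ of $Q'$ lie in a fixed disk $|z|\leq C$ of the affine line. Then $|z_1-z_2|\asymp d$, $|z_3-z_4|\asymp d'$, and $\prod_{i<j}|z_i-z_j|\asymp\varrho$. Write each rank one form $\phi(z_j)$ or $\phi'(z_j)$ as the square of a fixed complex linear form. This gives each $f$ nonzero numbers $s_j\ll1$ with
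$$f(z_j)=U^3s_j^2,\qquad g(z_j)=U^3s_js_j^0 .$$
If $z_j$ is real, then $s_j$ lies on a fixed line through $0$. At conjugate roots we take the $s_j$ to be conjugate.

Put $\sigma_j=s_j\max(1,\varrho/|s_j|)$. Replacing $s_j$ by $\sigma_j$ changes the cubics that interpolate $s_j^2$ and $s_js_j^0$ by $O(1)$, by Lagrange's formula. For a small constant $\gamma$, divide the $f$ according to each $\log\sigma_j$ to within $\gamma$. Then divide according to $\log(\sigma_1/\sigma_2)$ to within $\gamma d$, and $\log(\sigma_3/\sigma_4)$ to within $\gamma d'$. The last two quantities vary along lines, so there are $O(\log^4(2+1/\varrho)/dd')$ classes.

Let $f,f^0$ be in one class. Let $\mu$ be the linear polynomial with $\mu(z_j)=\sigma_j/\sigma_j^0$ for $j=1,2$, and define $\mu'$ using $j=3,4$. Both are within $1/2$ of $1$ on $|z|\leq2C$. If $F,F^0$ are the bounded cubics interpolating $\sigma_j^2$ and $(\sigma_j^0)^2$, then
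$$\frac{F+\mu\mu'F^0}{\mu+\mu'}$$
is holomorphic and bounded on this disk, and equals $\sigma_j\sigma_j^0$ at all four $z_j$. By Cauchy's formula its divided differences are bounded. Hence $\|g\|\ll U^3$.
\end{proof}

We can now prove Proposition~\ref{P:fiber}. Fix $f^0$ in a class, with its root $\theta$ and its $\delta,\delta',x,x'$, and take $\delta''=\delta\delta'$. For $f$ in the same class, $Q''$ is integral by Gauss's lemma. Evaluating \eqref{E:third} at $(\theta,1)$ shows that $Q''=ee'Q_y$, where $Q_y$ is formed with $\delta''$ and
$$y=\frac{g(\theta,1)}{\delta\delta'xx'}.$$
Comparing norms in \eqref{E:third} gives $|y|\ll U^3/(HH')$. By \eqref{E:ranges}, this radius is $\gg\lambda_3''$, so the number of lattice points is bounded by the volume. By (a) and (b), there are $O((ee')^{3/2}U^6/(HH')^3)$ possible $y$.

Each $y$ determines $g$ up to an integer multiple of the primitive form $f^0$. Since $\|g\|\ll\|f^0\|$, there are $O(1)$ possible $g$. Then \eqref{E:third} determines $f$, which proves the proposition.

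\section{Averages of the weights}\label{S:average}

Let $T(H,H')=\int_{\cL}\sum W(A,A')$. The sum is over classes of pencils with $\|\det A\|\leq H^2$ and $\|\det A'\|\leq H'^2$, with $e,e'$ squarefree and $\Delta\Delta'R\neq0$. We have shown that
\begin{equation}\label{E:total}
\sum_{X<D_K\leq2X}h_2(K)^2\ll X+\sum_{H,H'}\frac{U^6}{(HH')^3}\,T(H,H'),
\end{equation}
where $H,H'$ are powers of $2$ satisfying the first two conditions in \eqref{E:ranges}. Fix a sufficiently small absolute constant $\eta>0$.

\begin{proposition}\label{P:T}
We have $T(H,H')\ll X^\eps(HH')^6$. If $H\geq UX^{-\eta}$, then $T(H,H')\ll(\log X)^\eps(HH')^6$.
\end{proposition}

This implies Proposition~\ref{P:cubic}, because $H\ll U$, and for fixed $H$ the sum of $U^6(HH')^3$ over $H'$ is $O(X(H/U)^{3/2})$. We first control the factor $b$.

\begin{lemma}\label{L:tail}
For $Y,Y'\leq X$, we have $\int_{\cL}\sum b^{5/4}\ll X^\eps(YY')^3$, summed over primitive $Q,Q'$ with $\|Q\|\leq Y$, $\|Q'\|\leq Y'$, and $\Delta\Delta'R\neq0$.
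\end{lemma}
\begin{proof}
For any integral form $Q=(a_0,a_1,a_2)$ with $\Delta\neq0$, put $\nu(Q)=s(\Delta)d^{-3/2}$. By \eqref{E:coeff} and the divisor bound, each $\Delta\ll Y^2$ comes from $O(X^\eps Y)$ forms with $a_0\neq0$ and $\|Q\|\leq Y$. So these forms have $\sum\nu\ll X^\eps Y^3$. The forms with $a_0=0$ have $\Delta=a_1^2$ and $\sum\nu\ll Y^3t^2$. If $R\neq0$, the two leading coefficients are not both zero, and so $t^2\ll\max(Y,Y')$. Integrating, and allowing imprimitive forms, we get
\begin{equation}\label{E:nu}
\int_{\cL}\sum\nu(Q)\nu(Q')\ll X^\eps(YY')^3 .
\end{equation}

Now let $Q,Q'$ be primitive. Since $k$ divides the conductor, there is a basis in which $Q=(a_0,ka_1,k^2a_2)$ with $a_0$ prime to $k$. At each $p\mid k$, both roots of $Q(u,1)$ are divisible by $k$. So $k^2\mid R$ forces $k\mid Q'(0,1)$. Let $\Lambda_1\in\cL$ be $k^{-1/2}$ times the sublattice where $k\mid u$. Then $Q/k$ and $Q'$ are integral on $\Lambda_1$, with the same $d,d',\Delta'$.

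Given $\Lambda_1$ and $Q'$, the lattice $\Lambda$ is determined by a zero of $Q'$ in $\mathbb P^1(\Z/k)$, and there are $O(k^\eps\gcd(k,s(\Delta')))$ zeros. The Hecke correspondence is self-adjoint, so we may integrate over $\Lambda_1$ in place of $\Lambda$. Repeat the proof of \eqref{E:nu} with $Y/k$ for $Y$, summing over $Q/k$ and then over $k$ before $Q'$. Since $\sum_kk^{-3/2+\eps}\gcd(k,s(\Delta'))\ll X^\eps$, we obtain
$$\int_{\cL}\sum k^{3/2}k'(dd')^{-3/2}\ll X^\eps(YY')^3 .$$
Adding the symmetric estimate proves the lemma.
\end{proof}

A pencil $A$ is an embedding of the binary form $\det A$ in the ternary lattice of integral symmetric matrices. If the form is nondegenerate with squarefree content and has coefficients of size $X^{O(1)}$, there are $O(X^\eps)$ embeddings up to automorphisms of the lattice \cite[Proposition 3.4]{ELMV}. Also $W\ll X^\eps(ee')^{3/2}b$. So Lemma~\ref{L:tail}, with $Y=H^2/e$ and $Y'=H'^2/e'$, gives
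\begin{equation}\label{E:crude}
\int_{\cL}\sum W\cdot(bee')^{1/4}\ll X^\eps(HH')^6\sum_{e,e'}(ee')^{-5/4}\ll X^\eps(HH')^6 .
\end{equation}
This proves the first part of Proposition~\ref{P:T}.

For the second part, assume $H\geq UX^{-\eta}$. We discard three sets, each contributing $O((HH')^6)$.

First, by \eqref{E:crude}, we may assume $bee'\leq X^\eta$. Then $W\ll X^{3\eta/2+\eps}$.

Second, a lattice carries $O((HH')^6(1+t^2/H^2))$ pairs $(\det A,\det A')$, and it carries none unless $t\ll H'$. The integral of this count over $t>X^\eta$ is $O((HH')^6X^{-2\eta})$. So we may fix a lattice $\Lambda$ with $t\leq X^\eta$.

Third, we choose representatives for the pencils. By Witt's theorem, $A$ is $\SL_2(\R)$-congruent to a real pencil of norm $O(H)$. So by unfolding, the sum over classes is bounded by an integral over a second lattice $\Pi\in\cL$ of a sum over pencils integral on $\Pi$. If $t_1$ is the parameter of $\Pi$, the six coefficients of these pencils are $O(Ht^{\pm1}t_1^j)$ for $j=-2,0,2$. The first diagonal entry is not zero, because $\Delta\neq0$. Hence $t_1^2\ll Ht$, and there are $O(H^6(1+t_1^2t/H))$ pencils. As before, we may assume $t_1\leq X^\eta$. We treat $A'$ in the same way.

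Now $(A,A')$ runs over a box in $\Z^{12}$ of volume $\asymp(HH')^6$, with all sides $\gg X^{1/12-4\eta}$. Put
$$F=\Disc(\det A)\,\Disc(\det A')\,\Res(\det A,\det A').$$
Rescale the box to a fixed cube. By invariance, the three factors divided by $H^4$, $H'^4$, and $(HH')^4$ become fixed polynomials on the cube. Let $\E$ be the mean over points of the box with $F\neq0$, and set $W=0$ at the points that have been excluded. We must show $\E W\ll(\log X)^\eps$.

We use the following form of equidistribution. Take a periodic function and a Lipschitz function on the cube, with period, size, and Lipschitz constant all $X^{O(\eta)}$. Then the mean of their product is the product of their averages, up to $O(X^{-1/20})$.

The map $A\mapsto\det A$ is smooth outside codimension two, so $F$ has no repeated factor. Hence $p^j\mid F$ has density $O(p^{-j})$ for $j\leq2$, and density $O(p^{-j/C})$ for all $j$. Landreau's inequality \cite{Landreau} states that $\tau(n)^j\ll\sum_{m\mid n,\,m\leq X^\eta}\tau(m)^{C_j}$ for $n\leq X^C$. It follows that every moment of $\tau(|F|)$ is $(\log X)^{O(1)}$, and every moment of $\tau(s(F))$ is bounded. Every moment of $\log(2+1/\varrho)$ is also bounded on the points that remain, because $\varrho\gg|F|/(HH')^8$ there.

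An odd prime that divides $R$ and is not simple has $p^2\mid F$. So by H\"older's inequality, it suffices to prove that
\begin{equation}\label{E:goal}
\E\Big((ee')^{3/2}b\prod_p(1+\xi_p)\Big)^{\kappa}\ll(\log X)^{O(\eps)},\qquad\kappa=1+\eps,
\end{equation}
where excluded points again count as zero.

Let $\beta=(ee')^3(kk')^2$, which is at most $X^{4\eta}$. Let $1_m$ be the indicator of the conditions that $p^2\nmid e$, $p^2\nmid e'$, and $v_p(\beta)=v_p(m)$, for all $p\mid m$. It has period $m^{O(1)}$, and we write $\bar 1_m$ for its density. Put
$$
h=\min\Big(X^{2\eta},\frac{(HH')^2}{|\Disc(\det A)\Disc(\det A')|^{1/2}}\Big),\qquad
B_\kappa=h^\kappa\sum_{m\leq X^{4\eta}}m^{\kappa/2}1_m .
$$
Then $B_\kappa$ majorizes $((ee')^{3/2}b)^\kappa$ on the remaining points. We claim that for $\kappa\leq11/10$,
\begin{equation}\label{E:density}
\int h^\kappa\ll1\qquad\text{and}\qquad\sum_m m^{\kappa/2}\,\bar1_m\ll1 .
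\end{equation}

To see this, note that $\Disc(\det A)$ is a nondegenerate ternary quadratic form in the cross product of the two coefficient matrices of $A$. Over $\R$, that cross product $q$ has density $O(1/|q|)$. So the discriminant is at most $z$ in size on a set of measure $O(z\log(2+1/z))$, which gives the first bound.

Over $\Z_p$, the cross product has a $\GL_3(\Z_p)$-invariant distribution, and it is divisible by $p^j$ with probability $O(p^{-2j})$. Let $i$ be the valuation of the conductor of $\Delta$, and let $l=v_p(e)\leq1$. Then $l+i\geq j$ has probability $O(jp^{-2j})$, and $l=1$ has probability $O(p^{-3})$. The cases other than $(l,i)=(0,0),(0,1)$ therefore contribute $O(p^{-5/4})$ to the mean of $p^{\kappa(3l/2+i)}$. The case $(0,1)$ contributes $O(p^{-9/10})$. If $A$ is in that case and $A'$ is in the case $(0,0)$, then $p\mid k$ requires $Q'$ to vanish at the double root of $Q$ modulo $p$. This has conditional probability $O(1/p)$. Thus the factor at $p$ of the second sum in \eqref{E:density} is $1+O(p^{-5/4})$, proving the claim.

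We finish with a variant of Erd\H{o}s's method for divisor sums \cite{Erdos}. Let $z=X^{1/(\eps\log\log X)}$. Only $O(\eps\log\log X)$ primes larger than $z$ divide $F$, so they contribute a factor $(\log X)^{O(\eps)}$ to \eqref{E:goal}.

For $p\leq z$, put $\upsilon_p=(1+\xi_p)^\kappa-1$. This has period $p^2$, and it vanishes unless $p\mid F$ and $p\nmid\beta$. Multiplying $A'$ by a nonresidue changes the sign of $\xi_p$, so $\upsilon_p$ has mean $O(\eps/p)$. Extend $\upsilon$ multiplicatively to squarefree $z$-smooth integers, and let $Z=\sum_{n\leq X^\eta}\upsilon_n$. By equidistribution, the Chinese remainder theorem, and \eqref{E:density},
$$\E(B_\kappa Z)\ll\prod_{p\leq z}(1+C\eps/p)\ll(\log X)^{O(\eps)} .$$

The product $\prod_{p\leq z}(1+\upsilon_p)$ equals $Z$ unless $F$ has a squarefree $z$-smooth divisor $n\in(X^\eta,X^{2\eta}]$. For any fixed $j$, Rankin's method with exponent $j/\log z$ bounds the probability of this event by
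$$\sum_nC^{\omega(n)}/n\ll_j(\log X)^{C-j\eps\eta} .$$
On this event, the product and $Z$ are both at most $\tau(|F|)^2$ in size. Also $B_\kappa\leq\tau(|F|)B_{11/10}^{10\kappa/11}$. Taking $j$ large, H\"older's inequality and \eqref{E:density} show that the event contributes $O(1)$. This proves \eqref{E:goal}, and with it Propositions~\ref{P:T} and~\ref{P:cubic} and Theorems~\ref{T:key}, \ref{T:torsion}, and~\ref{T:main}.

\section{Other wreath products}\label{S:further}

We have not answered Wood's question for all of her groups. Our argument does not reach $S_2\wr S_5$, since Section~\ref{S:quartic} uses the cubic resolvent. Nor does it reach $S_3\wr S_2$, where the upper step of the tower is not abelian.

Theorem~\ref{T:torsion} is only an upper bound. That was enough for Theorem~\ref{T:main}, because the nontrivial characters $\chi_a$ affect only the error term. They should appear at the next order.

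\begin{question}
Does $(N_\Sigma(X)-C_\Sigma X\log X)/X$ have a limit as $X\ra\infty$?
\end{question}

One approach would be to turn Proposition~\ref{P:fiber} into an asymptotic formula on average over $A$ and $A'$. This would require an equidistribution theorem for the solutions of \eqref{E:third}, which we do not have.

\begin{thebibliography}{99}

\bibitem{ALOWW} Alberts, B., R. J. Lemke Oliver, J. Wang, and M. M. Wood, Inductive methods for counting number fields, {\it J. Reine Angew. Math.} {\bf 835} (2026), 3--61.

\bibitem{ASVW} Altu\u{g}, S. A., A. Shankar, I. Varma, and K. H. Wilson, The number of $D_4$-fields ordered by conductor, {\it J. Eur. Math. Soc.} {\bf 23} (2021), 2733--2785.

\bibitem{BBP} Belabas, K., M. Bhargava, and C. Pomerance, Error estimates for the Davenport--Heilbronn theorems, {\it Duke Math. J.} {\bf 153} (2010), 173--210.

\bibitem{HCL} Bhargava, M., Higher composition laws II: On cubic analogues of Gauss composition, {\it Ann. of Math.} {\bf 159} (2004), 865--886.

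\bibitem{BhQuartic} Bhargava, M., The density of discriminants of quartic rings and fields, {\it Ann. of Math.} {\bf 162} (2005), 1031--1063.

\bibitem{BhMass} Bhargava, M., Mass formulae for extensions of local fields, and conjectures on the density of number field discriminants, {\it Int. Math. Res. Not.} (2007), rnm052.

\bibitem{BSS} Bhargava, M., A. Shankar, and A. Swaminathan, The second moment of the size of the $2$-class group of monogenized cubic fields, preprint (2025).

\bibitem{BSTTTZ} Bhargava, M., A. Shankar, T. Taniguchi, F. Thorne, J. Tsimerman, and Y. Zhao, Bounds on $2$-torsion in class groups of number fields and integral points on elliptic curves, {\it J. Amer. Math. Soc.} {\bf 33} (2020), 1087--1099.

\bibitem{ELMV} Einsiedler, M., E. Lindenstrauss, Ph. Michel, and A. Venkatesh, The distribution of closed geodesics on the modular surface, and Duke's theorem, {\it Enseign. Math.} {\bf 58} (2012), 249--313.

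\bibitem{EPW} Ellenberg, J., L. B. Pierce, and M. M. Wood, On $\ell$-torsion in class groups of number fields, {\it Algebra Number Theory} {\bf 11} (2017), 1739--1778.

\bibitem{Erdos} Erd\H{o}s, P., On the sum $\sum_{k=1}^x d(f(k))$, {\it J. London Math. Soc.} {\bf 27} (1952), 7--15.

\bibitem{FLN} Frei, C., D. Loughran, and R. Newton, The Hasse norm principle for abelian extensions, {\it Amer. J. Math.} {\bf 140} (2018), 1639--1685.

\bibitem{GS} Granville, A. and K. Soundararajan, The distribution of values of $L(1,\chi_d)$, {\it Geom. Funct. Anal.} {\bf 13} (2003), 992--1028.

\bibitem{JPSS} Jacquet, H., I. I. Piatetski-Shapiro, and J. Shalika, Automorphic forms on $\GL(3)$ II, {\it Ann. of Math.} {\bf 109} (1979), 213--258.

\bibitem{Kedlaya} Kedlaya, K. S., Mass formulas for local Galois representations (with an appendix by D. Gulotta), {\it Int. Math. Res. Not.} (2007), rnm021.

\bibitem{Kluners} Kl\"uners, J., The distribution of number fields with wreath products as Galois groups, {\it Int. J. Number Theory} {\bf 8} (2012), 845--858.

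\bibitem{KM} Kowalski, E. and Ph. Michel, Zeros of families of automorphic $L$-functions close to $1$, {\it Pacific J. Math.} {\bf 207} (2002), 411--431.

\bibitem{Landreau} Landreau, B., A new proof of a theorem of van der Corput, {\it Bull. London Math. Soc.} {\bf 21} (1989), 366--368.

\bibitem{LS} Loughran, D. and T. Santens, The leading constant in Malle's conjecture, arXiv:2606.04983.

\bibitem{Ram} Ramakrishnan, D., Modularity of solvable Artin representations of $\operatorname{GO}(4)$-type, {\it Int. Math. Res. Not.} (2002), no. 1, 1--54.

\bibitem{Wood} Wood, M. M., Mass formulas for local Galois representations to wreath products and cross products, {\it Algebra Number Theory} {\bf 2} (2008), 391--405.

\bibitem{WoodRings} Wood, M. M., Rings and ideals parameterized by binary $n$-ic forms, {\it J. London Math. Soc.} {\bf 83} (2011), 208--231.

\bibitem{Yuan} Yuan, H., Counting sextic $S_4$-fields of type 6T7, arXiv:2612.14197.

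\end{thebibliography}
\end{document}
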